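\documentclass[twoside,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\ee{\mathrm e}
\newcommand\df{\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\Ord{\mathcal O}
\newcommand\Ot{\widetilde{\mathcal O}}
\newcommand\M{\mathcal M}
\newcommand\K{\mathcal K}
\newcommand\ip[2]{\langle#1,#2\rangle}
\DeclareMathOperator\diam{diam}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\proof{\noindent\emph{Proof.}\ \ }
\newcommand\qed{\hfill$\square$\medskip}
\newcommand\remark{\medskip\noindent{\bf Remark.}\ \ }

\begin{document}

\title{Transitions between quasi-resonances and the order of the Nekhoroshev exponent for steep Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider analytic perturbations of a steep integrable Hamiltonian with $n$ degrees of freedom and steepness indices $\alpha_j$. Guzzo, Chierchia and Benettin proved exponential stability of the actions with the exponent $1/(2n\alpha_1\cdots\alpha_{n-2})$, and conjectured that it is optimal. We disprove this conjecture for every $n\ge3$. Only one factor is needed for every three degrees of freedom: for indices bounded by $\alpha$ we obtain an exponent of order $\alpha^{-\lfloor n/3\rfloor}$, instead of $\alpha^{-(n-2)}$. We also construct diffusing orbits which show that the order cannot exceed $\alpha^{-\lfloor(n-2)/3\rfloor}$. This gives the optimal order for $n=5,8,11,\ldots$, and leaves a gap of one factor $\alpha$ for the other $n\ge5$.
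\end{abstract}

\section{Introduction and setup}

\subsection{Background and state of the art}

The subject of this paper is the time during which the actions of a nearly-integrable Hamiltonian system stay almost constant, when the integrable part is \emph{steep} but not convex.

Take a real analytic Hamiltonian $H=h(I)+f(\varphi,I)$ with $n$ degrees of freedom, where $f$ has size $\eps$. Nekhoroshev \cite{Nek} proved that, if $h$ satisfies the generic condition of steepness, all orbits obey
\begin{equation}\label{eq:nek}
|I(t)-I(0)|\le C\eps^b\qquad\text{for}\quad|t|\le\exp(c\,\eps^{-a}).
\end{equation}
The \emph{stability exponents} $a,b>0$ depend only on $n$ and on the \emph{steepness indices} $\alpha_1,\ldots,\alpha_{n-1}\ge1$. The best value of $a$ measures the highest possible speed of Arnold diffusion \cite{Arn}.

This value is known for quasi-convex $h$, whose indices all equal~1. One can take $a=b=1/(2n)$ \cite{LN,Pos}. With a smaller $b$, the exponent $a$ was brought close to $1/(2(n-1))$ in \cite{BM} and to $1/(2(n-2))$ in \cite{ZZ}. A series of examples \cite{Bes,LM,Zha,ZZ} shows that one cannot go further.

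In the steep case the exponents of \cite{Nek} were revisited in \cite{Nie04}. The best ones known to us are those of Guzzo, Chierchia and Benettin \cite{GCB},
\begin{equation}\label{eq:gcb}
a=\frac1{2n\,\alpha_1\alpha_2\cdots\alpha_{n-2}}\,,\qquad b=\frac a{\alpha_{n-1}}\,,
\end{equation}
who conjectured that this stability exponent is optimal. The same product appears in the estimates for finite smoothness \cite{BMM}. It arises because each passage from a resonance of multiplicity $j$ to one of multiplicity $j-1$ costs a factor $\alpha_j$. We know of no earlier examples showing how fast $a$ must decrease with the indices.

Our approach has a parallel in the theory of exponentially small splitting of separatrices. For a torus with silver frequency ratio, Delshams, Gonchenko and Guti\'errez \cite{DGG} (see also \cite{DGG2}) single out, at each scale, the few quasi-resonant harmonics that dominate. They locate the \emph{transition values} where this list changes, study them separately, and continue the transversality across them. There the frequency vector is fixed and the scale varies. Here similar transitions occur along an orbit, whose frequency vector varies.

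To prove stability, we show that the transitions between the quasi-resonances met by an orbit occupy a small part of its energy level. To prove instability, we use a Hamiltonian of the type considered in \cite{DGG}. A first dominant harmonic of its Melnikov potential keeps the splitting transverse, while the second one goes through a prescribed sequence of transitions and steers the actions.

Several other ideas are borrowed. The study of steepness along curves, with subanalytic geometry, is due to Niederman \cite{Nie04,Nie06}, and our random choice of $h$ is in the spirit of \cite{Nie07}. Energy conservation was combined with the crossing of resonances in \cite{BM}. Drift along straight lines of an energy level goes back to \cite{Nek}, and the tuning of a resonance by a slower action resembles modulational diffusion \cite{CLSV}. We also use the scattering map \cite{DLS}, the shadowing of its pseudo-orbits \cite{GLS}, broken orbits as in \cite{Bes}, and a selection by trigonometric kernels reminiscent of Herman's synchronization, as used in \cite{LM}.

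\subsection{Setup}

Let $B\subset\R^n$ be a closed ball. We assume that $h$ and $f$ are real analytic and bounded on a complex $\sigma$-neighborhood of $\T^n\times B$, and that $\|f\|:=\sup|f|\le\eps$ there. We write $\omega=\nabla h$, and $\pi_\Lambda$ for the orthogonal projection onto a subspace $\Lambda$.

The function $h$ is \emph{steep} on $B$, with indices $\alpha_j$, if $\omega\ne0$ on $B$ and there are $c_0,\xi_0>0$ with the following property. For every $I\in B$ and every subspace $\Lambda\perp\omega(I)$ of dimension $j\ge1$,
\begin{equation}\label{eq:steep}
\max_{0\le\eta\le\xi}\ \min_{v\in\Lambda,\,|v|=\eta}|\pi_\Lambda\omega(I+v)|\ge c_0\,\xi^{\alpha_j},\qquad0<\xi\le\xi_0 .
\end{equation}

We say that \eqref{eq:nek} \emph{holds} for $h$ if, for each smaller concentric ball $B'$, it is valid for all small $\eps$, all $f$ with $\|f\|\le\eps$ and all orbits with $I(0)\in B'$. We denote by $a_n(\alpha)$ the supremum of the $a$ for which \eqref{eq:nek} holds, with some $b>0$, for every steep $h$ with indices at most $\alpha$.

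The notations $X\preceq Y$ and $X=\Ord(Y)$ mean $|X|\le CY$, and $X\sim Y$ means $X\preceq Y\preceq X$. Constants may depend on $h$, $\sigma$ and the balls, but not on $\eps$, $f$ or the cut-off $K$ used below. For integer vectors, $|k|$ is the $\ell^1$ norm.

\subsection{Main result}

With the convention $\alpha_0=\alpha_{-1}=1$, put
\[
\gamma_j:=\max(\alpha_j+\alpha_{j-1},\,\alpha_{j-2}),\qquad
\Gamma:=\gamma_{n-2}\,\gamma_{n-5}\,\gamma_{n-8}\cdots
\]
The product runs over positive subscripts, so it has $\lfloor n/3\rfloor$ factors.

\begin{theorem}[\emph{main result}]\label{thm:main}\
\begin{itemize}
\item[\rm(a)] If $n\ge3$ and $h$ is steep, then \eqref{eq:nek} holds with
\[
a=\frac1{4n^2\,\Gamma}\,,\qquad b=\frac a{\alpha_{n-1}}\,.
\]
\item[\rm(b)] Let $n\ge5$ and $m=\lfloor(n-2)/3\rfloor$. There is a constant $A_n$ such that, for every integer $\beta\ge4$, some polynomial $h$ is steep on $\{|I|\le1/8\}$ with all indices $A_n\beta$ and has the following property. For every large integer $K$ there are a real trigonometric polynomial $f_K(\varphi)$ with $\|f_K\|\preceq K^{6-2\beta^m}$, and an orbit of $h+f_K$, such that
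\[
|I(0)|\preceq1/K,\qquad|I(t)-I(0)|\ge1/20\quad\text{for some }\ 0<t\le\exp(3K^2).
\]
Hence \eqref{eq:nek} fails for this $h$, whatever $b>0$, if $a>1/(\beta^m-3)$.
\end{itemize}
\end{theorem}

Taking $\beta=\lfloor\alpha/A_n\rfloor$ we get, for $n\ge5$ and large $\alpha$,
\[
\frac1{4n^2(2\alpha)^{\lfloor n/3\rfloor}}\le a_n(\alpha)\le\frac{C_n}{\alpha^{\lfloor(n-2)/3\rfloor}}\,.
\]
Thus \emph{for $n=3m+2$ the optimal exponent has exactly the order $\alpha^{-m}$}, whereas \eqref{eq:gcb} predicts $\alpha^{-3m}$.

When all indices equal $\alpha$, part~(a) improves both exponents of \eqref{eq:gcb} at once if $n\ge4$ and $\alpha$ is large, and also if $\alpha\ge2$ and $n$ is large. The conjecture fails for $n=3$ too, as shown in the remark that closes the paper.

\remark
We do not close the gap of one factor $\alpha$ for $n\not\equiv2\pmod3$. Nor do we optimize the constants depending on $n$. For small indices, and in particular in the quasi-convex case, the earlier estimates can be better than~(a).

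\section{Quasi-resonances along an orbit}

In this section and the next one, $h$ is steep, $\eps$ is small and $K=\eps^{-a}$. All scales $\rho$, $r$ are powers of $K$, up to constant factors, which tend to zero more slowly than $\sqrt\eps$. The \emph{quasi-resonances} of a point $I$ at scale $\rho$ span the subspace
\[
\Lambda(I,\rho):=\operatorname{span}_\R\{k\in\Z^n:\ |k|\le K,\ |\ip k{\omega(I)}|\le K\rho\}.
\]
Independent integer vectors span a parallelepiped of volume at least~1. So, if $\Lambda$ is spanned by $j$ independent quasi-resonances, the vectors of the dual basis have norm at most $K^{j-1}$, and
\begin{equation}\label{eq:cramer}
|\pi_\Lambda\omega(I)|\le jK^j\rho.
\end{equation}

We use two published results.

\medskip\noindent{\bf(N)} \emph{Normal form} (the Normal Form Lemma of \cite{Pos}, which needs no convexity). Suppose that $\Lambda(I,\rho)\subset\Lambda$ for all $I$ in a set $D\subset B$. Then there is a real analytic symplectic embedding, defined for actions in a $c\rho$-neighborhood of $D$ and moving them by $\Ord(\eps/\rho)$, which takes $H$ to $h+g+f_*$. Here $g$ has harmonics only in $\Lambda$, and $|\partial_\varphi f_*|\preceq\eps\,\ee^{-cK}$. The constants do not depend on $\Lambda$ or $D$. Since $\eps/\rho=o(\rho)$, the image contains $\T^n\times D$.

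\medskip\noindent{\bf(T)} \emph{Tameness} \cite{Har,Tei}. For a compact semianalytic set $X\subset\R^p\times\R^q$ there is $C$ such that every fiber $X_\lambda\subset\R^q$ has at most $C$ connected components, and any two points of a component are joined in it by a path of length at most $C$.

\medskip
An \emph{arc} will be the path $I(t)$, contained in a small neighborhood of $B'$, described by an orbit during a time at most $\ee^{cK}$. If $\Lambda(I,\rho)\subset\Lambda$ along an arc, then (N) and energy conservation give, for any two of its points,
\begin{equation}\label{eq:drift}
\operatorname{dist}(I'-I,\Lambda)\preceq\eps/\rho=o(\rho),\qquad|h(I')-h(I)|\le2\eps.
\end{equation}

\begin{lemma}\label{lm:path}
Let $\dim\Lambda=j$, with $1\le j\le n-1$. If a path in $B$ stays within $\delta$ of a translate of $\Lambda$, and $|\pi_\Lambda\omega|\le\delta$ on it, then its diameter is $\Ord(\delta^{1/\alpha_j})$.
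\end{lemma}

\proof
We may assume that $\delta$ is small. Let $I$ be the initial point, and let $\tilde\Lambda$ be the projection of $\Lambda$ onto $\omega(I)^\perp$. Then $\|\pi_\Lambda-\pi_{\tilde\Lambda}\|\preceq\delta$. Projecting the path onto $I+\tilde\Lambda$ moves it by $\Ord(\delta)$, and $|\pi_{\tilde\Lambda}\omega|\preceq\delta$ on the new path. By \eqref{eq:steep}, it cannot reach the distance $C\delta^{1/\alpha_j}$ from $I$ if $C$ is large.
\qed

\begin{lemma}\label{lm:rank}
Let $1\le j\le n-1$, and suppose that $\dim\Lambda(I,2\rho)\le j$ along an arc. Then either $\dim\Lambda(I,\rho)\le j-1$ at some point of the arc, or its diameter is $\Ord((K^j\rho)^{1/\alpha_j})$.
\end{lemma}

\proof
Suppose that $\dim\Lambda(I,\rho)=j$ everywhere. For $I'$ on the arc close to $I$, the space $\Lambda(I',2\rho)$ contains both $\Lambda(I,\rho)$ and $\Lambda(I',\rho)$, so the three spaces coincide. Hence $\Lambda(I,\rho)$ is constant along the arc. Now apply \eqref{eq:cramer}, \eqref{eq:drift} and Lemma~\ref{lm:path}.
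\qed

\section{Behavior near the transition points}

Lemma~\ref{lm:rank} lowers the multiplicity by one, at the cost of one index. We now lower it by three in a single step. Inside a resonance of multiplicity $j$, a space of quasi-resonances of dimension $j-2$ can be exchanged for another one only where the dimension reaches $j-1$. These are our \emph{transition points}. The next lemma confines them.

\begin{lemma}\label{lm:trans}
Let $2\le j\le n-1$, and let $\Lambda'\subset\Lambda$ have dimensions $j-1$ and $j$. For $I_0\in B$ and $0<\delta\le1$, the set
\[
X=\{I\in B\cap(I_0+\Lambda):\ |\pi_{\Lambda'}\omega(I)|\le\delta,\ |h(I)-h(I_0)|\le\delta\}
\]
is covered by $\Ord(1)$ sets of diameter $\Ord(\delta^{1/(\alpha_j+\alpha_{j-1})})$, uniformly in all the data.
\end{lemma}

\proof
Let $e\in\Lambda$ be a unit vector orthogonal to $\Lambda'$, and put $\xi=\delta^{\alpha_j/(\alpha_j+\alpha_{j-1})}\ge\delta$. We apply (T) with $I_0,\pi_{\Lambda'},e,\delta,\xi$ as independent parameters.

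On the part of $X$ where $|\ip e\omega|\le\xi$, we have $|\pi_\Lambda\omega|\le2\xi$. This part has $\Ord(1)$ components, each of diameter $\Ord(\xi^{1/\alpha_j})$ by Lemma~\ref{lm:path}.

Lift the part where $|\ip e\omega|\ge\xi$ to the set of pairs $(I,v)$ with $h(I)=h(I_0)+\delta v$ and $|v|\le1$. The lift has $\Ord(1)$ components, and two points of a component are joined by a path of length $\Ord(1)$ in the variables $(I,v)$. Along this path,
\[
\delta\,\df v=\ip e\omega\ip e{\df I}+\ip{\pi_{\Lambda'}\omega}{\df I},
\qquad\text{so}\qquad
|\ip e{\df I}|\le\frac\delta\xi\,(|\df v|+|\df I|).
\]
Therefore $I$ stays within $\Ord(\delta/\xi)$ of a translate of $\Lambda'$. Lemma~\ref{lm:path} bounds the diameter in $I$ by $\Ord((\delta/\xi)^{1/\alpha_{j-1}})$. By the choice of $\xi$, both bounds are the stated one.
\qed

We say that an arc has \emph{type} $(j,r)$ if its diameter is $r$ and one subspace of dimension $j$ contains $\Lambda(I,r)$ at all its points. Put $C_1=1+\operatorname{Lip}\omega$. Then
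\begin{equation}\label{eq:incl}
\Lambda(I,r)\subset\Lambda(I_*,C_1r)\qquad\text{if }|I-I_*|\le r.
\end{equation}

\begin{lemma}\label{lm:descent}
Let $1\le j\le n-2$, $j'=\max(j-3,0)$ and $r'=(rK^{-j^2})^{\gamma_j}$, and assume $r'/\sqrt\eps\to\infty$. Every arc of type $(j,r)$ contains an arc of type $(j',r')$.
\end{lemma}

\proof
Put $\rho=C_1r'$, so that $2\rho\le r$. By \eqref{eq:incl}, it is enough to find a point $I_*$ of the arc with $\dim\Lambda(I_*,\rho)\le j'$. For $j=1$ it is given by Lemma~\ref{lm:rank}, because $K\rho=o(r^{\alpha_1})$.

Let $j\ge2$, let $\Lambda$ be the subspace in the definition of the type, and let $I_0$ be a point of the arc. Call $I$ a transition point if $\dim\Lambda(I,2\rho)\ge j-1$. At such a point, $j-1$ independent quasi-resonances span some $\Lambda'\subset\Lambda$. Since $\Lambda$ contains $\Ord(K^j)$ integer vectors with $|k|\le K$, there are $\Ord(N)$ possible spaces $\Lambda'$, where $N=K^{j(j-1)}$.

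By \eqref{eq:cramer} and \eqref{eq:drift}, a transition point lies within $o(\rho)$ of the corresponding set $X$ of Lemma~\ref{lm:trans}, with $\delta\sim K^{j-1}\rho$. Hence the transition points are covered by $\Ord(N)$ sets of diameter
\begin{equation}\label{eq:small}
\Ord(\delta^{1/\gamma_j})=\Ord(rK^{j-1-j^2})=o(r/N).
\end{equation}

Project these sets onto the line through two points of the arc at distance $r$. Between those points, an interval of length $\sim r/N$ is left uncovered. The arc crosses the slab over this interval. So it has a subarc of diameter at least $cr/N$ on which $\dim\Lambda(I,2\rho)\le j-2$.

If $j=2$ we are done. If $j\ge3$, apply Lemma~\ref{lm:rank} to this subarc, with $j-2$ in place of $j$. Its second alternative would give a diameter $\Ord(\delta^{1/\gamma_j})$, since $\gamma_j\ge\alpha_{j-2}$. This is excluded by \eqref{eq:small}.
\qed

\section{A steep Hamiltonian with nested resonances}

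We turn to the example. From now on, constants may depend on $\beta$. Let $n=3m+2$, and name the actions
\[
y,\quad q_1,\ldots,q_m,\quad p_2,\ldots,p_m,\quad z_1,\ldots,z_{m-1},\quad s_1,s_2,s_3 .
\]
Put $z_m:=s_1-s_2$, and define
\begin{equation}\label{eq:h}
h=\frac{y^2}2+s_3+s_1s_2+\sum_{i=1}^m\Big(\frac{q_i^2}2-g_i(z_i)\Big)+\sum_{i=2}^m\Big(\frac{p_i^2}2-z_{i-1}p_i\Big),
\qquad g_i(z)=\frac{z^{2\beta}R_i(z)}2 .
\end{equation}
For the other values of $n$ we add half the squares of the one or two remaining actions. These behave like $y$ in Lemma~\ref{lm:steep}, and they stay at zero on our orbits.

The $R_i$ are polynomials of degree less than $2D$, where $D=m^2+m+2$. Their constant terms lie in $[1,2]$ and their other coefficients in $[-\frac14,\frac14]$, so $R_i\sim1$ on $[-\frac12,\frac12]$. We choose them by looking at the error of the trapezoidal rule,
\[
E_i(z,z'):=g_i(z')-g_i(z)-\tfrac12\big(g_i'(z)+g_i'(z')\big)(z'-z).
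\]

\begin{lemma}\label{lm:random}
There is $A\ge2$, depending only on $m$, such that the following holds for every $\beta$ and almost every choice of the $R_i$. Let $S\subset\{1,\ldots,m\}$, and let $Z\subset[-\frac12,\frac12]^S$ satisfy
\begin{equation}\label{eq:trap}
\Big|\sum_{i\in S}E_i(z_i,z_i')\Big|\le\delta\qquad\text{for all }z,z'\in Z.
\end{equation}
Then $Z$ is covered by $\Ord(1)$ sets of diameter $\Ord\big(\delta^{1/(\beta A^{|S|})}\big)$.
\end{lemma}

\proof
We may assume that $\delta$ is a small power of~2 and that $j=|S|\ge1$. Put $\eta=\delta^{1/A}$. Call a family of points \emph{spread} if, for each $i\in S$, their $i$-th coordinates are pairwise at least $\eta$ apart and satisfy $|z_i|^\beta\ge\eta$. We claim that almost surely, for all small $\delta$, no spread family $z^1,\ldots,z^D$ satisfies \eqref{eq:trap}.

Let $W\subset(\R^{3j})^D$ be the algebraic set of tuples $(z^l,u^l,v^l)_{l\le D}$ such that
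\[
\sum_{i\in S}\Big[u_i^{l'}-u_i^l-\tfrac12(v_i^l+v_i^{l'})(z_i^{l'}-z_i^l)\Big]=0\qquad\text{for all }l,l'.
\]
Adding the equations for $(1,l)$, $(l,l')$ and $(l',1)$, we see that the vectors $(z^l-z^1,v^l-v^1)$ are pairwise symplectically orthogonal. So the points $(z^l,v^l)$ lie in an affine $j$-plane of $\R^{2j}$. Moreover, these points and $\sum_iu_i^1$ determine all the sums $\sum_iu_i^l$. Therefore
\[
\dim W\le j(j+1)+Dj+D(j-1)+1\le2jD-1 .
\]

For a family satisfying \eqref{eq:trap}, put $u_i^l=g_i(z_i^l)$ and $v_i^l=g_i'(z_i^l)$. This tuple lies in a bounded set independent of $\beta$, and it satisfies the equations of $W$ up to $\delta$. By the {\L}ojasiewicz inequality it is within $\Ord(\rho)$ of $W$, where $\rho=\delta^\kappa$ and $\kappa>0$ depends only on $m$. By the covering bound for semialgebraic sets \cite{YC}, it lies in one of $\Ord(\rho^{1-2jD})$ fixed balls of radius $\Ord(\rho)$.

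For each ball that contains a tuple with spread $z$-part, fix one such $z$-part. If the polynomials $R_i$ produce a tuple in this ball, then the values of $g_i,g_i'$ at the fixed points are prescribed up to $\Ord(\rho)$. The linear map from the $2D$ coefficients of $R_i$ to these $2D$ values is a Hermite interpolation map. Its determinant has modulus
\[
\prod_l\big((z_i^l)^{2\beta}/2\big)^2\prod_{l<l'}(z_i^l-z_i^{l'})^4\ge c\,\eta^{3D^2}.
\]
So each ball accounts for a set of coefficients of measure $\Ord(\rho^{2jD}\eta^{-3mD^2})$. If $A\ge6mD^2/\kappa$, the total measure is $\Ord(\delta^{\kappa/2})$. The Borel--Cantelli lemma proves the claim.

Now we use induction on $|S|$. A maximal spread family in $Z$ has fewer than $D$ points. Hence $Z$ is covered by at most $mD$ slabs of the form $|z_i-\text{const}|<\eta$ or $|z_i|^\beta<\eta$, with $i\in S$. On such a slab $E_i=\Ord(\eta)$, and $z_i$ varies by at most $2\eta^{1/\beta}$. The other coordinates then satisfy \eqref{eq:trap} for $S\setminus\{i\}$, with $\Ord(\eta)$ in place of $\delta$, and the induction hypothesis applies.
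\qed

We fix one such choice of the $R_i$.

\begin{lemma}\label{lm:steep}
The polynomial \eqref{eq:h} is steep on $\{|I|\le1/8\}$, with all indices $\alpha=A^m\beta$.
\end{lemma}

\proof
We have $\partial_{s_3}h=1$, so $\omega\ne0$. Let $Y$ be a connected component of
\begin{equation}\label{eq:Y}
\{I\in I_0+\Lambda:\ |I|\le1/4,\ |\pi_\Lambda\omega(I)|\le\delta\}.
\end{equation}
For $I,I'\in Y$ we have $\ip{\omega(I)}{I'-I}=\Ord(\delta)$, and $h(I')-h(I)=\Ord(\delta)$ by (T). Thus
\[
h(I')-h(I)-\tfrac12\ip{\omega(I)+\omega(I')}{I'-I}=\Ord(\delta).
\]
The left side vanishes for polynomials of degree at most~2, so it equals $-\sum_iE_i(z_i,z_i')$. Since $Y$ is connected, Lemma~\ref{lm:random} shows that $z=(z_1,\ldots,z_m)$ varies by $\Ord(\delta^{1/\alpha})$ on $Y$.

Write $\Delta$ for increments between $I$ and $I'$. The relation $\ip{\Delta\omega}{\Delta I}=\Ord(\delta)$, together with $2\Delta s_1\Delta s_2=\Delta s_1^2+\Delta s_2^2-\Delta z_m^2$, gives
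\[
\Delta y^2+\Delta s_1^2+\Delta s_2^2+|\Delta q|^2+|\Delta p|^2\preceq|\Delta z|^2+\delta .
\]
Then $\ip\omega{\Delta I}=\Ord(\delta)$ bounds $\Delta s_3$. Hence $\diam Y\preceq\delta^{1/\alpha}$.

The set \eqref{eq:Y} has $\Ord(1)$ components. If it meets every sphere about $I_0$ of radius at most $\xi\le1/8$, it follows that $\xi\preceq\delta^{1/\alpha}$. This proves \eqref{eq:steep}.
\qed

Next we draw the route of the diffusion. Write $h=y^2/2+\bar h(J)$, and from now on let $\omega=\nabla\bar h$. Let $\hat J$ be $J$ without the coordinate $q_1$. Put
\[
r_i:=K^{-\beta^{m-i}}\quad(0\le i\le m),\qquad d:=r_0^3 .
\]

\begin{lemma}\label{lm:polygon}
For large $K$ there are a set $\K=-\K$ of $\sim K$ integer vectors of norm $\Ord(K)$, and a polygonal line in the $\hat J$-space with $\Ord(d^{-m})$ edges, each parallel to some $k\in\K$, with the following properties.
\begin{itemize}
\item[\rm(a)] The line lies in $\{|\hat J|\le1/10\}$. It starts within $\Ord(1/K)$ of the origin and ends with $s_1,s_2=1/20+\Ord(1/K)$.
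\item[\rm(b)] If $\hat J$ is within $d$ of an edge parallel to $k$, then $\bar h=0$ has a positive solution $q_1\sim r_0$, and $\ip k{\omega(J)}=o(r_0)$.
\end{itemize}
\end{lemma}

\proof
Put $G_i=\sqrt{2g_i}$. For small $z>0$ we have $G_i\sim z^\beta$ and $G_i'\sim z^{\beta-1}$. Call $(z_i,p_i,q_i)$ the $i$-th block. The first block consists of $z_1$ alone, and in the last one $z_m$ stands for $(s_1,s_2,s_3)$. Start at $s=(1/K,0,0)$, $z_i=r_i$, $p_i=0$, $q_i=G_i(r_i)$.

The point $s$ will climb a staircase on the doubly ruled surface $s_3=-s_1s_2$: we increase $s_1$ and $s_2$ alternately by $1/K$ until $s_2\ge1/20$. Then $z_m\in[1/K,2/K]$. Each stair is a segment with direction
\[
e_m=\partial_{s_1}-s_2\partial_{s_3}\qquad\text{or}\qquad e_m=-\partial_{s_2}+s_1\partial_{s_3},
\]
and $Ke_m$ is an integer vector. For $i<m$ put $e_i=\partial_{z_i}$. With $p_{m+1}:=0$, we have along the line of each stair
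\[
\ip{e_i}\omega=-G_i(z_i)G_i'(z_i)-p_{i+1},\qquad\omega_{p_i}=p_i-z_{i-1},\qquad\omega_{q_i}=q_i .
\]

We define recursively a \emph{move of level $i$}. It takes $z_i$ to a given value $\sim r_i$ and leaves the higher blocks fixed. A move of level~1 is a single edge along $e_1$. For $i\ge2$ we want to follow the curve $p_i=0$, $q_i=G_i(z_i)$. It lies in an affine 3-space with the basis
\[
\partial_{p_i}+\partial_{q_i},\qquad\partial_{p_i}+2\partial_{q_i},\qquad e_i+\partial_{p_i}+\partial_{q_i}.
\]
Replace the curve by a polygon with the same endpoints, at distance $\Ord(d)$ from it, made of $\Ord(1/d)$ edges of length $\Ord(d)$ in these three directions. Before each edge, insert a move of level $i-1$ which takes $z_{i-1}$ to
\[
G_i(z_i),\qquad2G_i(z_i),\qquad G_i(z_i)(1-G_i'(z_i)),
\]
respectively. These values are $\sim r_i^\beta=r_{i-1}$, and they make the product of $\omega$ with the direction of the edge $\Ord(d)$.

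Perform one move of level $m$ for each stair. Let $\K$ consist of the directions used and their opposites, those of level $m$ being multiplied by $K$. Within $d$ of the resulting line we have $z_i\sim r_i$, and the quantities $s_3+s_1s_2$, $p_i$ and $q_i-G_i(z_i)$, $i\ge2$, are $\Ord(d)$. So $\bar h=0$ reads $q_1^2=G_1(z_1)^2+\Ord(d)$, which gives $q_1\sim r_0$.

Near an edge of level $i\ge2$ we have $\ip k\omega=\Ord(Kd)$. Near an edge of level~1 we have $\ip k\omega=\Ord(Kr_0r_1^{\beta-1}+Kd)$. Both are $o(r_0)$.
\qed

\section{Dominant harmonics and the diffusing orbit}

Let $x$ and $\theta$ be the angles conjugate to $y$ and $J$. The angle $\theta_0$ conjugate to $q_1$ turns slowly, with frequency $q_1$, and will serve as a clock. List as $(k_l,\psi_l)$, $1\le l\le M$, all the pairs in $\K\times\{0,\frac\pi2,\pi,\frac{3\pi}2\}$, so that $M\sim K$. Put
\[
\lambda=K^3r_0,\qquad\mu=\ee^{-K^2},\qquad\nu=\mu^{1/4},\qquad T=\mu^{-3/2}.
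\]
The perturbation is
\begin{gather*}
f_K=\lambda^2(\cos x-1)+\lambda^2\mu\,u(x)F(\theta),\qquad u(x)=(1-\cos x)^2,\\
F(\theta)=\cos M\theta_0+\nu\sum_{l=1}^M\chi\Big(\theta_0-\frac{2\pi l}M\Big)^N\cos(\ip{k_l}\theta+\psi_l),\qquad
\chi(t)=\Big(\frac{\sin(Mt/2)}{M\sin(t/2)}\Big)^2 .
\end{gather*}
Here $N\ge2$ is a fixed integer with $K^{-N}=o(d^{m+1})$. The trigonometric polynomial $F$ has degree $\Ord(K)$, so it is at most $\ee^{\Ord(K)}$ on any fixed strip. Hence $\|f_K\|\preceq\lambda^2=K^{6-2\beta^m}$.

In the time $\tau=\lambda t$ the equations of motion are
\begin{equation}\label{eq:motion}
\ddot x=\sin x-\mu u'(x)F(\theta),\qquad\dot J=-\lambda\mu\,u(x)\nabla F(\theta),\qquad\dot\theta=\omega(J)/\lambda .
\end{equation}
Write $\zeta=(\theta,J)$, and let $\Phi^\tau\zeta=(\theta+\tau\omega(J)/\lambda,J)$ be the flow on $x=y=0$. Along the separatrix $x_0(\tau)=4\arctan\ee^\tau$, the \emph{Melnikov potential} is
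\[
L(\zeta)=\int_{-\infty}^\infty\frac4{\cosh^4\tau}\,F\big(\theta+\tau\omega(J)/\lambda\big)\,\df\tau .
\]
We write $\Ot(X)$ for a quantity bounded by $K^CX$, with $C$ independent of $K$.

\begin{lemma}\label{lm:link}Let $\zeta$ be real, with $|J|\le1/8$.
\begin{itemize}
\item[\rm(a)] There are solutions of \eqref{eq:motion} on $\pm\tau\ge0$, close to $x_0$ and with $x(0)=\pi$, which are asymptotic to $\Phi^\tau\zeta$. Let $\Psi^\pm(\zeta)$ be their $(\theta,J)$-components at $\tau=0$. The map $\mathcal S=(\Psi^+)^{-1}\circ\Psi^-$ satisfies, in the $C^1$ norm,
\[
\mathcal S=\mathrm{id}+\Ot(\mu),\qquad J(\mathcal S\zeta)=J-\lambda\mu\,\partial_\theta L(\zeta)+\Ot(\mu^2).
\]
\item[\rm(b)] For $T'\in[T/2,3T]$ there is a solution on $[0,T']$, called a \emph{link}, which depends continuously on $(\zeta,T')$. It has $x(0)=\pi$, $x(T')=3\pi$, and $\dot x>0$ at both ends. Its $(\theta,J)$-components at the ends are $\Psi^+(\zeta)$ and $\Psi^+(\zeta')$. The point $\zeta'$ and the energy of the link satisfy
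\[
\zeta'=\mathcal S\Phi^{T'}\zeta+\Ord(\ee^{-T/20}),\qquad H=\bar h(J)+\Ord(\ee^{-T/20}).
\]
\end{itemize}
\end{lemma}

\proof
Let $\bar x$ solve $\ddot x=\sin x$ and increase from $\pi$ to $3\pi$ on $[0,T']$. For $T'=\infty$ take $\bar x=x_0$. With $\tau_*=\min(\tau,T'-\tau)$, we have $v:=\dot{\bar x}\sim\ee^{-\tau_*}$ and $|\bar x-2\pi|\preceq\ee^{-\tau_*}$. Also $\bar x-x_0=\Ord(\ee^{-T'/2})$ on the first half of the interval, and symmetrically on the second half.

Since $v$ solves the linearized equation, the Dirichlet Green function of $\partial_\tau^2-\cos\bar x$ is, for $\tau\le\tau'$,
\[
-v(\tau)v(\tau')\int_0^\tau v^{-2}\ \cdot\ \frac{\int_{\tau'}^{T'}v^{-2}}{\int_0^{T'}v^{-2}}=\Ord(\ee^{-|\tau-\tau'|}).
\]
The quotient is read as~1 if $T'=\infty$. The Green operator $\mathcal G$ is therefore bounded, uniformly in $T'$, for the norms $\sup\ee^{\kappa\tau_*}|\xi|$ with $\kappa=\frac14,\frac12$. For $x=\bar x+\xi$, the first equation of \eqref{eq:motion} becomes
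\begin{equation}\label{eq:fix}
\xi=\mathcal G\big[\sin(\bar x+\xi)-\sin\bar x-\xi\cos\bar x-\mu u'(\bar x+\xi)F(\theta)\big].
\end{equation}

(a) Take $T'=\infty$ and $\kappa=\frac12$, and let $\zeta$ vary in a complex $\lambda K^{-2}$-neighborhood of its real domain. Along $\Phi^\tau\zeta$, the function $F$ and its first two derivatives are $\Ot(\ee^{\tau/2})$. On the other hand, $u,u',u''$ at $x_0+\xi$ are $\Ord(\ee^{-\tau})$.

Let $\vartheta(\tau)$ be the deviation of $\theta(\tau)$ from $\theta+\tau\omega(J)/\lambda$. The other two equations are
\[
J(\tau)=J+\lambda\mu\int_\tau^\infty u\,\nabla F,\qquad
\vartheta(\tau)=-\frac1\lambda\int_\tau^\infty\big(\omega(J(\tau'))-\omega(J)\big)\,\df\tau' .
\]
Insert the first into the second. Together with \eqref{eq:fix}, this is a fixed point problem for $(\xi,\vartheta)$. The map sends $0$ to $\Ot(\mu)$, and its Lipschitz constant on the ball of radius $\sqrt\mu$ is $\Ord(\sqrt\mu)$. Its fixed point is $\Ot(\mu)$ and holomorphic in $\zeta$.

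Setting $\xi=\vartheta=0$ in the integral for $J(0)$ causes an error $\Ot(\mu^2)$. The half-line $\tau\le0$ is treated in the same way, and Cauchy's estimates give~(a).

(b) Take $\kappa=\frac14$ and $w=\ee^{-\tau_*/4}$. Given a real $\xi$ with $\|\xi\|\le\sqrt\mu$, solve the last two equations of \eqref{eq:motion} forward from $\Psi^+(\zeta)$, and insert $\theta$ in \eqref{eq:fix}. For two choices of $\xi$, the differences satisfy
\[
|\Delta\dot J|\le\Ot(\mu)\,w\,(\|\Delta\xi\|+|\Delta\theta|),\qquad|\Delta\dot\theta|\le\Ot(1)\,|\Delta J| .
\]
On the first half of the interval $\int\tau w=\Ord(1)$, so $|\Delta J|\le\Ot(\mu)\|\Delta\xi\|$. On the second half, $|\Delta J|\le\Ot(\mu)(\|\Delta\xi\|+w\sup|\Delta\theta|)$. Integrating, we get $\sup|\Delta\theta|\le\Ot(\mu T)\|\Delta\xi\|$.

Hence \eqref{eq:fix} is a contraction of the ball, with constant $\Ord(\sqrt\mu)+\Ot(\mu^2T)=o(1)$. Its fixed point is the link. It is continuous in $(\zeta,T')$, as one sees by rescaling the interval.

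Finally, take the solution of~(a) for $\zeta$ on $\tau\ge0$. Take also the one for $\Phi^{T'}\zeta$ on $\tau\le0$, shifted by $T'$ in time and by $2\pi$ in $x$. Near $\tau=T'/2$ both are within $\Ord(\ee^{-T'/4})$ of the orbit $x=2\pi$, $\Phi^\tau\zeta$. Glue them there with a cut-off function.

By the same difference estimates, the glued function solves \eqref{eq:fix} up to an error of norm $\Ot(T\ee^{-T'/8})$. So the link differs from it by $\Ot(T^2\ee^{-T'/8})=\Ord(\ee^{-T/20})$ in $x$, $\theta$ and $J$, and by the equation also in $\dot x$. The solutions of~(a) have energy $\bar h(J)$, and (b) follows.
\qed

The two solutions of~(a) that meet at $\Psi^-(\zeta)$ form a homoclinic orbit when their energies agree. So the splitting is measured by the scalar function
\[
\M(\zeta):=\bar h(J(\mathcal S\zeta))-\bar h(J).
\]
The first dominant harmonic, $\cos M\theta_0$, produces simple zeros of $\M$. The choice of the zero decides which harmonic $k_l$ comes second.

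\begin{lemma}\label{lm:pseudo}
There are $\ell=\Ot(\mu^{-5/4})$, points $\zeta_0^*,\ldots,\zeta_\ell^*$ on $\bar h=0$ and times $T_i^*\in[T,2T]$ such that, for $0\le i<\ell$,
\[
\zeta_{i+1}^*=\mathcal S\Phi^{T_i^*}\zeta_i^*,\qquad\M(\Phi^{T_i^*}\zeta_i^*)=0,\qquad
\frac\df{\df\tau}\M(\Phi^\tau\zeta_i^*)\ge\mu r_0^2\ \text{ for }|\tau-T_i^*|\le1 .
\]
Their actions $\hat J$ follow the line of Lemma~\ref{lm:polygon} from end to end, at distance at most $d$.
\end{lemma}

\proof
Start over the first vertex. Suppose that $\zeta_i^*$ has $\bar h=0$ and $q_1>0$, and that it lies within $d$ of the current edge, oriented by $k\in\K$. By Lemma~\ref{lm:polygon}, $q_1\sim r_0$, so $Mq_1/\lambda\preceq K^{-2}$. Lemma~\ref{lm:link}(a) gives, in the $C^1$ norm,
\[
\M=\lambda\mu\,Mq_1L_0\sin M\theta_0+\Ot(\mu\nu),\qquad
L_0=\int_{-\infty}^\infty\frac{4\cos(Mq_1\tau/\lambda)}{\cosh^4\tau}\,\df\tau=\frac{16}3+o(1).
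\]
Thus, whenever the clock passes through a value $2\pi l/M$, the function $\M(\Phi^\tau\zeta_i^*)$ has a zero within $\Ot(\nu)$, with the stated bound on the derivative.

Consider one turn of the clock, beginning at $\tau=T+1$. During it, $\ip k\theta$ changes by $2\pi\ip k\omega/q_1=o(1)$. So there is $l$ with $k_l=k$ and $\sin(\ip k\theta+\psi_l)\ge2/3$ throughout this turn. Let $T_i^*$ be the zero associated with this $l$.

The kernel $\chi$ equals~1 at $0$ and vanishes at the other multiples of $2\pi/M$ modulo $2\pi$. It satisfies $0\le\chi\le1$, and $|\chi'|\le M$ by Bernstein's inequality. So in the integral $L(\Phi^{T_i^*}\zeta_i^*)$, each kernel with index $l'\ne l$ is $\Ord\big((K^{-2}(1+|\tau|))^N\big)$. These terms contribute $\Ord(\nu K^{2-2N})$ to the gradient in the angles conjugate to $\hat J$. In the term with index $l$, the kernel tends to~1 and the phase is almost constant on bounded $\tau$-intervals. Hence
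\[
\hat J_{i+1}-\hat J_i=\lambda\mu\nu\,\big(c_ik+\Ord(K^{-N})\big),\qquad3\le c_i\le6 .
\]
The relation $\bar h=0$ is preserved because $\M=0$. The inequality $q_1>0$ is preserved because the step is $\Ot(\mu)$.

Pass to the next edge as soon as the vectors $\lambda\mu\nu c_ik$ add up to at least the current edge. Each edge takes $\Ord(1/(\lambda\mu\nu))$ steps and adds an error $\Ord(K^{-N})$. The accumulated error is $\Ord(d^{-m}K^{-N})=o(d)$. So the induction reaches the last vertex.
\qed

\noindent\emph{Proof of Theorem~\ref{thm:main}.}\ \
(a) With $K=\eps^{-a}$, we have $\sqrt\eps=K^{-2n^2\Gamma}$ and $\eps^b=K^{-1/\alpha_{n-1}}$. Suppose that an orbit starting in $B'$ moves by $\eps^b$ within the time $\ee^{cK}$. Stopping it at the first such moment, we get an arc.

Put $\rho=C_1K^{-n-1}$. By \eqref{eq:cramer} and $\omega\ne0$, we have $\dim\Lambda(I,2\rho)\le n-1$ everywhere. Since $(K^{n-1}\rho)^{1/\alpha_{n-1}}=o(\eps^b)$, Lemma~\ref{lm:rank} and \eqref{eq:incl} give a subarc of type $(n-2,K^{-n-1})$.

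Apply Lemma~\ref{lm:descent} for $j=n-2,n-5,\ldots$ Each step replaces the scale $K^{-\kappa}$ by $K^{-\gamma_j(\kappa+j^2)}$. As every $\gamma_j$ is at least~2, the last exponent is at most
\[
\Gamma\,\big(n+1+2(n-2)^2\big)<2n^2\,\Gamma .
\]
So all the scales are admissible, and we end with an arc of type $(0,r)$. By \eqref{eq:drift} its diameter is $o(r)$, a contradiction.

\medskip
(b) Take $h$ as in \eqref{eq:h} and $A_n=A^m$. It remains to shadow the sequence of Lemma~\ref{lm:pseudo}. Put $\delta_i=T^{3(i-\ell-1)}$. Since $\ell\log T=o(T)$, the errors $\ee^{-T/20}$ are much smaller than $\delta_0T^{-2}$.

Let the times vary in the box $|T_i-T_i^*|\le\delta_i$, $0\le i<\ell$, and put $T_\ell=T$. Starting from $\zeta_0=\zeta_0^*$, let $\zeta_{i+1}$ be the point $\zeta'$ of the link with data $(\zeta_i,T_i)$. We claim that
\[
|\zeta_i-\zeta_i^*|\le\delta_iT^{-2}.
\]
Indeed, the flow $\Phi$ has speed $\Ot(1)$, and the Lipschitz constants of $\Phi^{T_i}$ and $\mathcal S$ are $\Ot(T)$ and $\Ord(1)$. So the bound for $i$ gives $|\zeta_{i+1}-\zeta_{i+1}^*|=\Ot(\delta_i)\le T\delta_i=\delta_{i+1}T^{-2}$.

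Let $H_i$ be the energy of the $i$-th link, which is continuous on the box. By Lemma~\ref{lm:link}(b),
\[
H_{i+1}-H_i=\M(\Phi^{T_i}\zeta_i)+\Ord(\ee^{-T/20})=\M(\Phi^{T_i}\zeta_i^*)+\Ot(\delta_i/T).
\]
On the face $T_i=T_i^*\pm\delta_i$, the main term has the sign $\pm$ and modulus at least $\mu r_0^2\delta_i$. It dominates the error, because $1/T=\mu^{3/2}$. By the Poincar\'e--Miranda theorem, all the $H_i$ coincide at some point of the box.

Consecutive links then share $x$ modulo $2\pi$, as well as $\theta$, $J$ and the energy. Both have $y>0$ at the junction, so they share $y$ too, and the links form a true orbit. It starts with $|I|\preceq1/K$ and ends with $s_1,s_2=1/20+\Ord(1/K)$. The time spent is at most $3T\ell/\lambda=\Ot(\mu^{-11/4})\le\exp(3K^2)$.
\qed

\remark
For $n=3$ the order of \eqref{eq:gcb} agrees with part~(a), but the exponents are still not optimal. Take any $a<1/(3(\alpha_1+2))$ and $b<a/\alpha_2$, and put $r=c'K^{-3}$ with $c'$ small. As above, an arc of diameter $\eps^b$ contains one of type $(1,r)$. By \eqref{eq:drift}, $h$ then varies by $\Ord(\eps/r)$ on a straight segment of length $r/2$.

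By Lemma~\ref{lm:path}, the derivative of $h$ along this segment has modulus at least $cr^{\alpha_1}$ somewhere. Markov's inequality, applied to a Taylor polynomial of degree greater than $\alpha_1+1$, shows that $h$ varies by at least $cr^{\alpha_1+1}$. Hence $r^{\alpha_1+2}\preceq\eps$, which is false. So \eqref{eq:nek} holds for these $a$ and $b$, and both can be taken larger than in \eqref{eq:gcb} when $\alpha_1>2$.

\end{document}
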